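\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[The length of four-dimensional minimal model programs]{Mixed Hodge theory and the length of four-dimensional minimal model programs}
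\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of steps in an arbitrary minimal model program for a projective klt pair of dimension at most four. The bound is a computable function of the coefficients of the boundary and of the log discrepancies and Betti numbers of one log resolution. No positivity is assumed for the boundary or the log canonical class. In dimension four this removes the bigness hypothesis from the effective termination theorems of Han--Liu--Zhuang and Hashizume. The proof uses an integer-valued difficulty, a lower bound for it coming from mixed Hodge theory (Corollary \ref{purity}), and an estimate for its growth under a single flip (Proposition \ref{growth}).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By work of Shokurov \cite{sh} and Kawamata--Matsuda--Matsuki \cite{kmm}, flips of terminal varieties terminate in dimensions three and four. The proofs count divisors of small discrepancy and classes of algebraic cycles. They give more than termination, since the counts on the initial variety bound the length of every sequence of flips.

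Following Han--Liu--Zhuang \cite{hlz}, one says that \emph{effective termination} holds for a pair if there is a common bound for the lengths of all its minimal model programs. This is not a formal consequence of termination. A variety may have infinitely many negative extremal rays, as does the product of $\mathbb{P}^2$ with the blow-up of $\mathbb{P}^2$ at nine very general points. The tree of all programs may then have infinite valence, and such a tree can have arbitrarily long branches without having an infinite one. Effective termination is known in every dimension for klt pairs whose boundary or log canonical class is big \cite{hash}; in that case only finitely many models occur. In this paper we prove it for all projective klt pairs of dimension four.

We fix the following conventions.

\begin{notation}\label{notation}
\begin{enumerate}
\item {\rm (Pairs)} We work over $\C$. A \emph{pair} $(X,\Delta)$ consists of a normal projective variety and an effective $\R$-divisor such that $K_X+\Delta$ is $\R$-Cartier. A \emph{divisor over $X$} is a prime divisor $F$ on a normal birational model, identified with its valuation $\ord_F$. We write $A_{X,\Delta}(F)$ for its log discrepancy, and $A_X(F)$ if $\Delta=0$. Cohomology has rational coefficients unless indicated otherwise.

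\item {\rm (Programs)} A \emph{program of length $\ell$} for a $\Q$-factorial klt pair $(X,\Delta)$ is a sequence
\[ (X,\Delta)=(X_0,\Delta_0)\dashrightarrow (X_1,\Delta_1)\dashrightarrow\dots\dashrightarrow (X_\ell,\Delta_\ell) \]
of divisorial contractions and flips of $(K_{X_i}+\Delta_i)$-negative extremal rays. We write step $i$ as $X_i\to Z_i\leftarrow X_{i+1}$, with $Z_i=X_{i+1}$ in the divisorial case, and put $A_i=A_{X_i,\Delta_i}$. By \cite[Lemma 3.38]{km},
\begin{equation}\label{mono} A_i(F)\le A_{i+1}(F), \end{equation}
and the inequality is strict unless the step is an isomorphism at the generic point of the center of $F$.

\item {\rm (Complexity)} Every klt pair $(X,\Delta)$ has a projective log resolution $W\to X$ on which the prime divisors $G_1,\dots,G_k$ of log discrepancy less than one are pairwise disjoint \cite[Proposition 2.36]{km}. Let $M\ge2$ be an integer. The pair has \emph{complexity at most $M$} if the non-zero coefficients of $\Delta$ are at least $1/M$ and, for some such $W$,
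\[ \dim H^2(W),\ \ \dim H^4(W),\ \ \sum_j\dim H^2(G_j),\ \ \max_j A_{X,\Delta}(G_j)^{-1} \]
are all at most $M$. Every klt pair has finite complexity.
\end{enumerate}
\end{notation}

Our main result is the following.

\begin{theorem}\label{main} {\rm (Effective termination in dimension four)}
There is a computable function $L$ such that every program for a $\Q$-factorial klt pair of dimension at most four and complexity at most $M$ has length at most $L(M)$.
\end{theorem}

The dimension enters only through the fact that a flip of a fourfold removes or creates a surface. Theorem \ref{main} is deduced from a statement that holds in every dimension.

\begin{theorem}\label{main2} {\rm (Programs that move in codimension two)}
Let $(X,\Delta)$ be a $\Q$-factorial klt pair of dimension $n\ge3$ and complexity at most $M$. Suppose that for every flip in a program for $(X,\Delta)$, the flipping locus or the flipped locus has a component of codimension two. Then the program has length at most $L(M)$.
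\end{theorem}

\begin{remark}
\begin{enumerate}
\item {\rm (Termination in dimension four)} After the terminal case \cite{kmm}, termination was proved by Fujino \cite{fuj} for canonical pairs, and by Alexeev--Hacon--Kawamata \cite{ahk} for klt pairs whose anti-log canonical class is effective. The pseudo-effective case is treated by Moraga \cite{mor} and Chen--Tsakanikas \cite{ct}, following Birkar \cite{bir}. The recent preprint \cite{oai} proves termination without pseudo-effectivity, for generalized log canonical K\"ahler fourfolds with rational data. Its statement gives no bound on the length. We do not use it, and we claim no priority for termination itself or for ingredients that its proof may share with ours.

\item {\rm (Effective termination)} Han--Liu--Zhuang \cite{hlz} proved effective termination in dimension at most five for klt pairs of general type and for pseudo-effective klt pairs with big boundary. They also gave explicit bounds for several classes of programs in lower dimension. Hashizume \cite{hash} proved effective termination in all dimensions when $\Delta$ or $K_X+\Delta$ is big. To our knowledge no bound was known for an arbitrary klt fourfold pair.

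\item {\rm (Sources of the method)} The difficulty is due to Shokurov \cite{sh}, and counting cycles of codimension two goes back to \cite{kmm}. From \cite{ahk} we take the use of Picard numbers to regularize infinite families of divisors, and the lifting of a klt flip to a program for a terminal pair with smaller coefficients. The induction in Proposition \ref{growth} is a form of the weighting of difficulties used in \cite{ahk,hlz}. For threefolds, the relation between third cohomology and local class groups used in Section \ref{hodge} appears in Namikawa--Steenbrink \cite{ns}.

\item {\rm (Limitations)} Our function $L$ is a tower of exponentials, and is presumably far from optimal. We obtain no bound for arbitrary programs in dimension five, and we do not treat log canonical pairs.
\end{enumerate}
\end{remark}

We describe the proof. For $1<d\le2$ we define an integer $N(d)$, a regularized number of divisors with log discrepancy between $1$ and $d$. Apart from a bounded number of \emph{critical} steps, finitely many of these integers are non-increasing, and one of them drops whenever a subvariety of codimension two is created.

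Two problems remain, both caused by exceptional divisors with log discrepancy just below one. First, $N(d)$ need not be non-negative, because each intersection of two such divisors contributes negatively. We bound it from below using the fact that two-forms on a klt variety acquire no poles on a resolution. Second, $N(d)$ may jump up at a critical step. We bound it from above by an integer, the \emph{size}, which is multiplied by at most a constant in each step. The size at the start of a run of non-critical steps bounds the length of the run, and hence the size at the start of the next run.

\section{A difficulty with a threshold}\label{diff}

In this section we define the integers $N(d)$ and compare them under birational maps. From now on $n\ge3$ denotes the dimension.

\begin{notation}
\begin{enumerate}
\item {\rm (Terminal pairs)} A pair $(Y,B)$ is \emph{terminal} if $Y$ is $\Q$-factorial, the coefficients of $B$ are less than one, and $A_{Y,B}(F)>1$ for every $F$ exceptional over $Y$. We write $B=\sum b_jB_j$, with distinct prime $B_j$ and $b_j>0$. The variety $Y$ is smooth in codimension two. For a subvariety $\Gamma\subset Y$ of codimension two, let $F_\Gamma$ be the divisor obtained by blowing up its generic point. Then $A_{Y,B}(F_\Gamma)=2-\mult_\Gamma B$, so that
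\begin{equation}\label{mult} \mult_\Gamma B<1. \end{equation}

\item {\rm (Echoes)} Let $H$ be a smooth divisor on a smooth variety $V$ and $\Gamma\subset H$ a prime divisor. Put $F_{\Gamma,1}=F_\Gamma$. Let $F_{\Gamma,m+1}$ be obtained by blowing up the intersection of $F_{\Gamma,m}$ with the strict transform of $H$. These are the \emph{echoes} of \cite{ahk}. For $F$ exceptional over $V$, the number $A_{V,H}(F)$ is a positive integer, and it equals one exactly for the echoes. Since $\ord_{F_{\Gamma,m}}H=m$, we have
\[ A_{V,bH}(F_{\Gamma,m})=1+m(1-b). \]
For $b<1$ and $1<d\le 2$ put
\[ \mu(b,d)=\#\{m\ge1 \mid 1+m(1-b)<d\}. \]
A component $B_j$ is \emph{active at $d$} if $\mu(b_j,d)\ge1$, that is, if $b_j>2-d$. Note that $\mu(b,d)\ge2$ implies $b>1/2$.

\item {\rm (Open varieties)} For a smooth quasi-projective variety $U$ with smooth projective compactification $\overline U$, put
\[ \chi(U)=\rho(\overline U)-\#\{\text{prime divisors in }\overline U\setminus U\},\qquad u(U)=\dim\Gr_2^WH^1(U). \]
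Here $\rho$ is the Picard number and $\Gr^W$ refers to the weight filtration \cite{del}. Both numbers are extended additively to disjoint unions.
\end{enumerate}
\end{notation}

\begin{lemma}\label{chi} {\rm (Picard numbers of open varieties)}
\begin{enumerate}
\item $\chi(U)$ is independent of $\overline U$. Removing from $U$ a proper closed subset with $c$ divisorial components lowers it by $c$.
\item $\chi(U)\ge-u(U)$.
\item If $U$ is open in a normal projective variety $V$, and $V\setminus U$ contains $c$ prime divisors, then $u(U)\le c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two compactifications are dominated by a third. Under a birational morphism of smooth projective varieties, the Picard numbers differ by the number of exceptional divisors. This gives the first claim.

If $\overline U\setminus U$ is a simple normal crossing divisor, then $u(U)$ is the dimension of the space of linear relations among its components in $H^2(\overline U)$. The components span a space of dimension at most $\rho(\overline U)$, which gives the second claim. For the third, take $\overline U$ to be a resolution of $V$. Its exceptional divisors are linearly independent in $H^2(\overline U)$ by the negativity lemma.
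\end{proof}

\begin{definition}\label{defN} {\rm (Difficulty below $d$)}
Let $(Y,B)$ be a terminal pair. For each $j$ choose a dense open set $U_j\subset B_j$ along which $Y$ and $\Supp B$ are smooth. A divisor $F$ exceptional over $Y$ is \emph{special} if $A_{Y,B}(F)<2$ and its center is not the closure of a prime divisor of some $U_j$. Let $\cS$ be the set of special divisors. For $1<d\le2$ define
\[ N_{Y,B}(d)=\#\{F\in\cS\mid A_{Y,B}(F)<d\}+\sum_j\mu(b_j,d)\,\chi(U_j). \]
Unless stated otherwise the $U_j$ are taken as large as possible.
\end{definition}

\begin{lemma}
The set $\cS$ is finite, and $N_{Y,B}(d)$ is independent of the $U_j$.
\end{lemma}

\begin{proof}
Finiteness is as in \cite{ahk}, and we recall the argument. Let $Y'\to Y$ be a log resolution. Let $E=\sum E_l$ be the sum of the exceptional divisors and the strict transforms of the $B_j$, and put $a_l=A_{Y,B}(E_l)>0$. For $F$ exceptional over $Y'$ we have
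\[ A_{Y,B}(F)=A_{Y',E}(F)+\sum_l a_l\ord_F E_l , \]
where the first term is a non-negative integer. Suppose that $A_{Y,B}(F)<2$. If the first term is zero then $F$ is toroidal with bounded weights, which leaves finitely many possibilities. Otherwise the first term is one and the sum is less than one. Since the pair is terminal, $a_l>1$ for exceptional $E_l$, and $a_l+a_{l'}>1$ whenever two components meet. So the center of $F$ lies on no component of $E$ except the strict transform of a single $B_j$. Thus $F=F_{\Gamma,m}$ for a prime divisor $\Gamma$ of this strict transform and some $m\le\mu(b_j,2)$. All but finitely many such $\Gamma$ are strict transforms of prime divisors of $U_j$.

Removing a prime divisor from $U_j$ lowers $\chi(U_j)$ by one, and adds to $\cS$ exactly $\mu(b_j,d)$ echoes of log discrepancy less than $d$. So $N_{Y,B}(d)$ is unchanged.
\end{proof}

\begin{example}
\begin{enumerate}
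\item {\rm (Empty boundary)} If $B=0$ then $N_{Y,B}(2)$ is Shokurov's difficulty.
\item {\rm (Hyperplanes)} Let $B$ be a sum of $k$ general hyperplanes in $\mathbb{P}^n$ with very small coefficients. The special divisors are the blow-ups of the pairwise intersections, and $\chi(U_j)=2-k$. Hence $N_{Y,B}(2)=-k(k-3)/2$. So there is no lower bound for the difficulty of an arbitrary terminal pair.
\end{enumerate}
\end{example}

\begin{proposition}\label{compare} {\rm (Comparison of difficulties)}
Let $(Y,B)$ and $(Y^+,B^+)$ be terminal pairs. Let $\phi:Y\dashrightarrow Y^+$ be a birational map that contracts $e$ prime divisors and whose inverse contracts none. Fix $1<d\le 2$, and suppose that
\begin{enumerate}
\item $A_{Y,B}\le A_{Y^+,B^+}$;
\item $\phi$ induces a bijection between the components of $B$ and of $B^+$;
\item corresponding coefficients satisfy $\mu(b_j,d)=\mu(b_j^+,d)$.
\end{enumerate}
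Then the number of divisors $F$ exceptional over $Y$ with $A_{Y,B}(F)<d\le A_{Y^+,B^+}(F)$ is at most
\[ N_{Y,B}(d)-N_{Y^+,B^+}(d)+e. \]
\end{proposition}

\begin{proof}
Choose the $U_j$ so small that $\phi$ is an isomorphism near them and that they can be used in Definition \ref{defN} for both pairs. The terms involving $\chi(U_j)$ then agree. A divisor centered on a prime divisor of $U_j$ has log discrepancy less than $d$ for both pairs or for neither. Consider the remaining divisors. Each one counted by $N_{Y^+,B^+}(d)$ is either contracted by $\phi$, or is exceptional over $Y$ and is counted by $N_{Y,B}(d)$. The divisors in the statement are counted by $N_{Y,B}(d)$ only.
\end{proof}

\section{A lower bound via mixed Hodge theory}\label{hodge}

In this section we show that for boundary components which are exceptional over a klt variety, the negative part of the difficulty is compensated by special divisors. Let $Y$ be a projective $\Q$-factorial terminal variety, and let $\iota:Y^{\sm}\to Y$ be the inclusion of its smooth locus.

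\begin{definition} {\rm (Nodal divisors)}
A divisor $F$ over $Y$ is \emph{nodal} if $A_Y(F)=2$, its center has codimension three, and $\ord_FG\ge1$ for every prime divisor $G\subset Y$ containing the center.
\end{definition}

The basic example is the blow-up of an ordinary double point of a threefold.

\begin{lemma}\label{local} {\rm (Nodal divisors from the link)}
Let $C$ be a sufficiently small dense open subset of a component of $\Sing Y$ of codimension three. Then there are at least $\dim H^0(C,R^3\iota_*\Q)$ nodal divisors with center $\overline C$.
\end{lemma}

\begin{proof}
Put $k=\dim H^0(C,R^3\iota_*\Q)$. Let $\eta$ be the generic point of $C$, and let $R^h\subset R$ be the henselization and the strict henselization of $\cO_{Y,\eta}$.

We first show that $\Cl(R^h)$ has rank at least $k$. For $C$ small, the restrictions of $R^2\iota_*\Q$ and $R^3\iota_*\Q$ to $C$ are local systems. They are dual to each other, by Poincar\'e duality on the five-dimensional link of a transversal slice. Fix a prime $p$, and let $S$ be the punctured spectrum of $R$. Under the comparison with \'etale cohomology, $R^2\iota_*\Q_p|_C$ corresponds to the representation of the absolute Galois group of $\C(\eta)$ on $H^2(S,\Q_p)$. Tate twists are trivial, since $\C\subset\C(\eta)$.

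Project a neighborhood of $\eta$ to $\mathbb{A}^{n-3}$, generically finitely on $C$, and take the geometric generic fiber. This exhibits $R$ as the henselization of an isolated rational threefold singularity over a field isomorphic to $\C$. The class group of the analytic local ring of such a singularity is the second integral cohomology of its link \cite[Satz 6.1]{fle}, and it is equal to $\Cl(R)$ by \cite[Theorem 3.10]{art}. Hence the Galois equivariant map
\[ c_1:\Cl(R)\otimes\Q_p\to H^2(S,\Q_p) \]
is surjective. Every divisor on $\operatorname{Spec}R$ has a finite Galois orbit. So the Galois group acts on $H^2(S,\Q_p)$ through a finite quotient, and this representation and its dual have invariants of the same dimension, namely $k$. The invariants are spanned by sums of Galois orbits of divisors, and these sums come from $R^h$. This proves the bound on the rank.

Now represent $k$ independent classes in $\Cl(R^h)$ by Weil divisors on an affine \'etale neighborhood $(Y',\eta')\to(Y,\eta)$ with $\C(\eta')=\C(\eta)$. Let $Y''\to Y'$ be a small projective $\Q$-factorialization \cite[Corollary 1.4.3]{bchm}. It is an isomorphism over the smooth locus, and its fiber over $\eta'$ has dimension at most one. Let $\Gamma_1,\dots,\Gamma_q$ be the one-dimensional components of this fiber.

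If $q<k$, then the strict transform of some non-zero integral combination of our divisors has degree zero on every $\Gamma_a$. It is therefore numerically trivial over a neighborhood of $\eta'$. By the relative base point free theorem \cite[Theorem 3.24]{km}, the combination is $\Q$-Cartier at $\eta'$, a contradiction. So $q\ge k$.

The variety $Y''$ is terminal, and the closures of the $\Gamma_a$ have codimension two. So $Y''$ is smooth at their generic points. Blowing these up gives $q$ distinct divisors with center $\eta'$ and log discrepancy two. Since $Y'\to Y$ is \'etale and $\C(\eta')=\C(\eta)$, divisors centered at $\eta'$ correspond bijectively to divisors centered at $\eta$, with the same log discrepancies.

Finally let $G\subset Y$ be a prime divisor through $\eta$. It is $\Q$-Cartier. Its pullback to $Y''$ has integral coefficients, since $Y''\to Y'$ is small, and contains every $\Gamma_a$. So it has multiplicity at least one along $\Gamma_a$. Thus the $q$ divisors are nodal.
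\end{proof}

\begin{notation}
Let $D\subset Y$ be a reduced divisor.
\begin{enumerate}
\item $D^\circ\subset D$ is the open set along which $Y$ and $D$ are smooth.
\item $\gamma(D)$ is the number of components of $\Sing D$ of codimension two in $Y$.
\item $\nu(D)$ is the number of nodal divisors with center contained in $D$. It is finite, since these divisors are special for $(Y,\epsilon D)$ with $\epsilon>0$ small.
\end{enumerate}
\end{notation}

\begin{proposition}\label{units} {\rm (Weight two classes on the boundary)}
We have
\[ u(D^\circ)\le\dim\Gr_4^WH^2(Y^{\sm}\setminus D)+\gamma(D)+\nu(D). \]
\end{proposition}

\begin{proof}
Put $\Sigma=Y^{\sm}\cap\Sing D$ and $Y_1=Y^{\sm}\setminus\Sigma$. The Gysin sequence
\[ H^2(Y^{\sm}\setminus D)\to H^1(D^\circ)(-1)\to H^3(Y_1)\to H^3(Y^{\sm}\setminus D) \]
is an exact sequence of mixed Hodge structures. If $I$ is the kernel of the last map, it suffices to show that $\dim\Gr_4^WI\le\gamma(D)+\nu(D)$.

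Since $\Sigma$ has codimension at least two, there is an exact sequence
\[ 0\to H^3(Y^{\sm})\to H^3(Y_1)\to H^4_\Sigma(Y^{\sm}), \]
whose last term has dimension $\gamma(D)$. So it suffices to show that $\dim\Gr_4^WI'\le\nu(D)$, where
\[ I'=\ker\big(H^3(Y^{\sm})\to H^3(Y^{\sm}\setminus D)\big). \]

Remove from $\Sing Y$ a closed set of codimension at least four in $Y$. We obtain an open set $Y_2\subset Y$ whose singular locus is a disjoint union of sets $C$ as in Lemma \ref{local}. Because of the codimension, restriction of intersection cohomology $IH^3(Y)\to IH^3(Y_2)$ is an isomorphism. The unshifted intersection complex of $Y_2$ is $\tau_{\le2}R\iota_*\Q$. This gives an exact sequence
\[ IH^3(Y)\to H^3(Y^{\sm})\to\bigoplus_CH^0(C,R^3\iota_*\Q). \]
By the decomposition theorem \cite{bbd}, classes in the image of the first map extend to a resolution of $Y$, and so lie in $W_3H^3(Y^{\sm})$. A class in $I'$ has zero component at each $C$ not contained in $D$, because it vanishes near a general point of that $C$. Hence
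\[ \dim\Gr_4^WI'\le\dim(I'/W_3I')\le\sum_{C\subset D}\dim H^0(C,R^3\iota_*\Q)\le\nu(D), \]
by Lemma \ref{local}.
\end{proof}

For a reduced divisor $D_X$ on a normal variety $X$, let $h(D_X)$ denote the number of prime divisors on the normalization of $D_X$ that map into $\Sing X\cup\Sing D_X$.

\begin{corollary}\label{purity} {\rm (Compensation over a klt variety)}
Let $f:Y\to X$ be a birational morphism to a projective $\Q$-factorial klt variety. For every reduced divisor $D\subset Y$,
\[ \chi(D^\circ)+\gamma(D)+\nu(D)\ge-h(f_*D). \]
In particular the left side is non-negative if $D$ is exceptional.
\end{corollary}

\begin{proof}
Let $\widetilde X\to X$ be a log resolution that is an isomorphism over $X^{\sm}$, with exceptional divisor $E$. By Greb--Kebekus--Kov\'acs--Peternell \cite[Theorem 1.4]{gkkp}, every regular two-form on $X^{\sm}$ extends to a regular form on $\widetilde X$. So
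\[ F^2H^2(X^{\sm},\C)=H^0(\widetilde X,\Omega^2(\log E))=H^0(\widetilde X,\Omega^2) \]
lies in $W_2$. Since $\Gr_4^WH^2(X^{\sm})$ has type $(2,2)$, it vanishes.

Put $D_X=f_*D$. Removing a closed set of codimension at least two from a smooth variety does not change $H^2$. So the Gysin sequence for the smooth part of $D_X$ in $X^{\sm}\setminus\Sing D_X$, together with Lemma \ref{chi}, gives
\[ \dim\Gr_4^WH^2(X^{\sm}\setminus D_X)\le u\big((X^{\sm}\cap D_X)\setminus\Sing D_X\big)\le h(D_X). \]
After removal of a closed set of codimension at least two, $X^{\sm}\setminus D_X$ becomes an open subset of $Y^{\sm}\setminus D$. On $H^2$ of a smooth variety, the kernel of restriction to a dense open set is spanned by divisor classes. Restriction is therefore injective on $\Gr_4^W$, and
\[ \dim\Gr_4^WH^2(Y^{\sm}\setminus D)\le h(D_X). \]
Now apply Proposition \ref{units} and Lemma \ref{chi}.
\end{proof}

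\section{Terminal models and growth in one step}\label{step}

In this section we lift a program to a sequence of terminal pairs, and show that their numerical data grow by at most a constant factor in each step. Fix a program for a $\Q$-factorial klt pair $(X,\Delta)$ of complexity at most $M$, and fix $W,G_1,\dots,G_k$ as in Notation \ref{notation}. Note that $k\le M$. The symbols $C_1,C_2,\dots$ denote positive integers that are computable from $M$ alone.

The pair
\[ (Y_{-1},B^{(-1)})=\Big(W,\ \sum_j(1-A_0(G_j))G_j\Big) \]
is terminal, and its log discrepancies are at most $A_0$. By \eqref{mono}, every divisor with $A_i<1$ is one of the $G_j$, and all values of $A_i$ are at least $1/M$. Put $Z_{-1}=X_0$.

\begin{proposition}\label{lift} {\rm (Lifting to terminal pairs, compare \cite{ahk})}
There are terminal pairs $(Y_i,B^{(i)})$ and crepant birational morphisms $f_i:(Y_i,B^{(i)})\to(X_i,\Delta_i)$, for $0\le i\le\ell$, with the following property. For $-1\le i<\ell$ put
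\[ \widehat B^{(i)}=\sum_{G\subset Y_i}\max\{0,1-A_{i+1}(G)\}\,G\ \le\ B^{(i)}, \]
where $G$ runs over the prime divisors. Then $(Y_{i+1},B^{(i+1)})$ is obtained from $(Y_i,\widehat B^{(i)})$ by a program that contracts no component of $\widehat B^{(i)}$.
\end{proposition}

\begin{proof}
Suppose that $(Y_i,B^{(i)})$ has been constructed. The pair $(Y_i,\widehat B^{(i)})$ is terminal. On a common resolution, with projections $p$ to $Y_i$ and $q$ to $X_{i+1}$, write
\[ p^*(K_{Y_i}+\widehat B^{(i)})=q^*(K_{X_{i+1}}+\Delta_{i+1})+E. \]
Then $p_*E\ge0$, and $-E$ is $p$-nef because $K_{X_{i+1}}+\Delta_{i+1}$ is ample over $Z_i$. So $E\ge0$ by the negativity lemma. Every prime divisor of $X_{i+1}$ appears on $Y_i$ with the same coefficient, so $E$ is $q$-exceptional. Thus $X_{i+1}$ is the log canonical model of $(Y_i,\widehat B^{(i)})$ over $Z_i$.

Since $Y_i\to Z_i$ is birational, some program for $(Y_i,\widehat B^{(i)})$ over $Z_i$ ends with a good minimal model \cite{bchm}. Call it $(Y_{i+1},B^{(i+1)})$. It has a crepant morphism to $(X_{i+1},\Delta_{i+1})$.

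A prime divisor $G$ contracted by this program has its log discrepancy strictly increased, so $A_{i+1}(G)>\min\{1,A_{i+1}(G)\}$. Hence $A_{i+1}(G)>1$, and $G$ is not a component of $\widehat B^{(i)}$. Divisors exceptional over $Y_i$ also have $A_{i+1}>1$. So the new pair is terminal.
\end{proof}

For each $(Y,B)=(Y_i,B^{(i)})$ we have $\rho(Y)\le M$. The boundary $B$ has at most $M$ components, and $\mu(b_j,d)\le M$. For $i\ge0$, the components with $b_j<1/M$ are exceptional over $X_i$.

For a projective variety $V$ of dimension $n$, let $r(V)$ be the dimension of the subspace of $H_{2n-4}(V)$ spanned by subvarieties of codimension two. Pushing forward cycles shows that $r(X_i)\le r(Y_i)$.

\begin{lemma}\label{cycles} {\rm (Cycles of codimension two, compare \cite{kmm})}
Let $V,V^+$ be projective varieties of dimension $n$ with a common dense open set $U$. Suppose that $V^+\setminus U$ has codimension at least two, and has $q$ components of codimension two. Then $r(V^+)\le r(V)+q$. The inequality is strict if $V\setminus U$ contains a subvariety of codimension two.
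\end{lemma}

\begin{proof}
The spaces of cycle classes of $V$ and $V^+$ have the same image in the Borel--Moore homology of $U$. For $V^+$ the kernel has dimension at most $\dim H_{2n-4}(V^+\setminus U)=q$. For $V$ the kernel contains the class of each subvariety of codimension two lying in $V\setminus U$. Such a class is non-zero because $V$ is projective.
\end{proof}

Some special divisors have the same log discrepancy as a first echo, whatever the coefficients. We group these with the echoes.

\begin{definition} {\rm (Size of a terminal pair)}
Let $(Y,B)$ be a terminal pair, with the $U_j$ as large as possible. A special divisor $F$ is \emph{simple of type $j$} if
\[ A_Y(F)=2,\qquad \ord_FB_j=1,\qquad \ord_FB_l=0\quad(l\ne j). \]
Let $t_j$ be the number of these. Let $s(d)$ be the number of special divisors that are not simple and have $A_{Y,B}<d$. The \emph{size} of $(Y,B)$ is
\[ P(Y,B)=1+r(Y)+s(2)+\sum_j\max\{0,\ t_j+\chi(U_j)\}. \]
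We write $P_i=P(Y_i,B^{(i)})$.
\end{definition}

The pair $(Y_{-1},B^{(-1)})$ has no special divisors, so $P_{-1}\le 2M+1$. A simple divisor of type $j$ has log discrepancy $2-b_j$. Hence
\begin{equation}\label{split}
N_{Y,B}(d)=s(d)+\sum_{j\text{ active at }d}\tau_j(d),\qquad \tau_j(d)=t_j+\mu(b_j,d)\chi(U_j).
\end{equation}

\begin{lemma}\label{upper} {\rm (The size bounds the difficulty)}
If $0\le B'\le B^{(i)}$ and $1<d\le2$, then $N_{Y_i,B'}(d)\le MP_i$.
\end{lemma}

\begin{proof}
Compute $N_{Y_i,B'}(d)$ with the open sets $U_j$ belonging to $B^{(i)}$. If $B_j$ does not occur in $B'$, a divisor centered on a prime divisor of $U_j$ has $A_{Y_i,B'}\ge2$. So every special divisor for $B'$ is special for $B^{(i)}$. Those that are not simple for $B^{(i)}$ contribute at most $s(2)$. Those that are simple of type $j$ contribute only if $\mu=\mu(b_j',d)\ge1$. In that case
\[ t_j+\mu\,\chi(U_j)\le\mu\,(t_j+\chi(U_j))\le M\max\{0,t_j+\chi(U_j)\}.\qedhere \]
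\end{proof}

\begin{lemma}\label{onecomp} {\rm (Lower bound for one component)}
Let $(Y,B)=(Y_i,B^{(i)})$ with $i\ge0$.
\begin{enumerate}
\item If $b_j\ge1/M$ then $\chi(U_j)\ge-Ms(2-b_j)$.
\item If $b_j<1/M$ then $t_j+\chi(U_j)\ge-s(2-b_j)$.
\end{enumerate}
In both cases $\tau_j(d)\ge-M^2s(2-b_j)$ whenever $B_j$ is active at $d$.
\end{lemma}

\begin{proof}
Let $c$ be the number of subvarieties $\Gamma\subset B_j\setminus U_j$ of codimension two in $Y$. Along each of them $\Supp B$ has multiplicity at least two. So $F_\Gamma$ is special, is not simple, and has log discrepancy less than $2-b_j$. In particular $c\le s(2-b_j)$.

Suppose that $b_j\ge1/M$. By \eqref{mult} we have $\mult_\Gamma B_j<M$, so fewer than $M$ prime divisors of the normalization of $B_j$ lie over each $\Gamma$. Lemma \ref{chi} gives $\chi(U_j)\ge-Mc$.

Suppose that $b_j<1/M$. Then $D=B_j$ is exceptional over $X_i$. The set $U_j$ is obtained from $D^\circ$ by removing $c-\gamma(D)$ prime divisors. So Corollary \ref{purity} gives
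\[ \chi(U_j)+c+\nu(D)\ge0. \]
A nodal divisor centered in $B_j$ is special. Either it is simple of type $j$, or it is not simple and has log discrepancy less than $2-b_j$. It is not one of the $F_\Gamma$, since its center has codimension three. Hence $c+\nu(D)\le t_j+s(2-b_j)$.

The last claim follows because $\mu(b_j,d)\le M$ in the first case and $\mu(b_j,d)=1$ in the second.
\end{proof}

\begin{proposition}\label{growth} {\rm (Growth in one step)}
We have $P_{i+1}\le C_1P_i$ for $-1\le i<\ell$.
\end{proposition}

\begin{proof}
Write $(Y,\widehat B)=(Y_i,\widehat B^{(i)})$ and $(Y^+,B^+)=(Y_{i+1},B^{(i+1)})$. The symbols $b_j,U_j,t_j,\tau_j,s$ will refer to the second pair, and $N^+=N_{Y^+,B^+}$. Put $Q=MP_i+M$.

The two pairs have the same boundary coefficients, so Proposition \ref{compare} applies for \emph{every} $d\in(1,2]$. Let $v(d)$ be the number of divisors $F$ exceptional over $Y$ with $A_{Y,\widehat B}(F)<d\le A_{Y^+,B^+}(F)$. With Lemma \ref{upper} we obtain
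\begin{equation}\label{allQ} N^+(d)+v(d)\le Q,\qquad 1<d\le2. \end{equation}

Order the coefficients so that $b_1\ge\dots\ge b_m$, where $m\le M$. Put $d_l=2-b_l$ and $d_{m+1}=2$. A component $B^+_j$ can be active at $d_l$ only if $j<l$. By \eqref{split}, \eqref{allQ} and Lemma \ref{onecomp},
\[ s(d_l)\le Q+M^2\sum_{j<l}s(d_j). \]
By induction $s(d_l)\le(1+M^2)^{l-1}Q$. So every value of $s$ is at most
\[ \sigma=(1+M^2)^MQ. \]
Lemma \ref{onecomp} now gives $\tau_j(d)\ge-M^2\sigma$ for active components. Using \eqref{split} and \eqref{allQ} again,
\[ N^+(d)\ge-M^3\sigma,\qquad v(d)\le Q+M^3\sigma,\qquad \tau_j(2)\le Q+M^3\sigma. \]
If $\mu(b_j,2)=1$ then $t_j+\chi(U_j)=\tau_j(2)$. Otherwise $b_j>1/2$, so $\chi(U_j)\ge-M\sigma$, and
\[ t_j+\chi(U_j)=\tau_j(2)-(\mu(b_j,2)-1)\chi(U_j)\le\tau_j(2)+M^2\sigma. \]

It remains to bound $r(Y^+)$. By Lemma \ref{cycles}, $r(Y^+)\le r(Y)+q$, where $q$ counts the subvarieties $\Gamma\subset Y^+$ of codimension two at whose generic point $Y^+\dashrightarrow Y$ is not an isomorphism. At most $s(2)$ of these lie in $\Sing\Supp B^+$. For any other, $A_{Y^+,B^+}(F_\Gamma)=d_l$ for some $l\le m+1$. The strict form of \eqref{mono}, applied to the program in Proposition \ref{lift}, gives $A_{Y,\widehat B}(F_\Gamma)<d_l$. So either $F_\Gamma$ is counted by $v(d_l)$, or it is one of the at most $M$ prime divisors of $Y$ that are contracted. Therefore
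\[ q\le\sigma+M+(M+1)(Q+M^3\sigma). \]
Since $P_i\ge1$, each summand of $P_{i+1}$ is at most $P_i$ times a constant computable from $M$.
\end{proof}

\section{The length of a program}

In this section we divide the program into a bounded number of runs, and bound the length of each run by the size at its start. We keep the notation of Section \ref{step}, and write $N_i=N_{Y_i,B^{(i)}}$.

\begin{notation} {\rm (Thresholds)}
Let $\Lambda$ be the set of positive numbers of the form $2-\sum n_bb$, where $b$ runs over the distinct non-zero coefficients of $\Delta$ and $n_b\in\Z_{\ge0}$. Put $\cD=\Lambda\cap(1,2]$. Then $2\in\cD$ and $\#\Lambda\le(2M)^M$.
\end{notation}

\begin{lemma}\label{codimtwo} {\rm (Points of codimension two)}
Let $\Gamma\subset X_i$ be a subvariety of codimension two.
\begin{enumerate}
\item There is a divisor $F$ with center $\Gamma$ and an integer $1\le q\le2M$ such that $qA_i(F)\in\Lambda$.
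\item At most $2M$ prime divisors of the normalization of $\Supp\Delta_i$ lie over $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
A klt variety has quotient singularities in codimension two, see \cite[Section 9]{gkkp}. So there is a smooth variety $X'$, a dominant quasi-finite morphism $\phi:X'\to X_i$ that is \'etale in codimension one, and a subvariety $\Gamma'\subset X'$ of codimension two dominating $\Gamma$. The valuation $\ord_{F_{\Gamma'}}$ restricts to $q\ord_F$, for a divisor $F$ with center $\Gamma$ and a positive integer $q$. By the ramification formula in the proof of \cite[Proposition 5.20]{km},
\[ qA_i(F)=2-\mult_{\Gamma'}\phi^*\Delta_i. \]
The left side is positive, so it lies in $\Lambda$. Since $A_i(F)\ge1/M$ we have $q\le2M$.

The same formula shows that $\phi^*\Supp\Delta_i$ has multiplicity less than $2M$ along $\Gamma'$. It therefore has fewer than $2M$ branches there. The map induced by $\phi$ on strict henselizations is finite and surjective, so each branch of $\Supp\Delta_i$ along $\Gamma$ is dominated by one of these. This gives the second claim.
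\end{proof}

\begin{proposition}\label{lower} {\rm (Upper bounds give lower bounds)}
Let $i\ge0$ and $Q\ge1$. If $N_i(d)\le Q$ for all $d\in\cD$, then $N_i(d)\ge-C_2Q$ for all $d\in\cD$.
\end{proposition}

\begin{proof}
Write $f:(Y,B)\to(X_i,\Delta_i)$ for the terminal model. Call a subvariety $\Gamma\subset X_i$ of codimension two a \emph{crossing} if it lies in $\Sing\Supp\Delta_i$ and $f$ is an isomorphism over its generic point. Its \emph{level} is $2-b\in\cD$, where $b$ is the largest coefficient of a component of $\Delta_i$ containing $\Gamma$. Let $T(d)$ be the number of crossings of level $d$.

Fix $d\in\cD$. Let $D$ be the union of the components of $B$ that are active at $d$, and put $h(d)=h(f_*D)$. We claim that
\begin{equation}\label{low} N_i(d)\ge T(d)-h(d). \end{equation}
Put $\mu_j=\mu(b_j,d)$. Let $c$ be the number of subvarieties of codimension two of $Y$ contained in $D\cap\Sing\Supp B$, and let $c_j$ be the number of these lying in $B_j$. The following special divisors have log discrepancy less than $d$.
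\begin{enumerate}
\item The divisors $F_\Gamma$ for these $c$ subvarieties.
\item The $\nu(D)$ nodal divisors centered in $D$.
\item The divisors $F_\Gamma$ for the $T(d)$ crossings of level $d$. Their centers do not lie in $D$.
\item For each $j$ with $\mu_j\ge2$, the echoes $F_{\Gamma,m}$ along $B_j$, where $2\le m\le\mu_j$ and $\Gamma$ is one of the $c_j$ subvarieties.
\end{enumerate}
In the last item $b_j>1/2$. So by \eqref{mult}, $B_j$ is smooth at the generic point of $\Gamma$, and $\Gamma$ lies on no other component with coefficient greater than $1/2$. It follows that all the listed divisors are distinct. Summing over the active components, we get
\[ N_i(d)\ge T(d)+\nu(D)+\Big(c+\sum_j\chi(U_j)\Big)+\sum_j(\mu_j-1)\big(c_j+\chi(U_j)\big). \]
If $\mu_j\ge2$ then $c_j+\chi(U_j)\ge0$, by Lemma \ref{chi} applied to the normalization of $B_j$. The union of the active $U_j$ is obtained from $D^\circ$ by removing $c-\gamma(D)$ prime divisors, so
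\[ c+\sum_j\chi(U_j)=\gamma(D)+\chi(D^\circ). \]
Now \eqref{low} follows from Corollary \ref{purity}.

Next we bound $h(d)$. Each prime divisor counted by $h(d)$ lies over a subvariety $\Gamma\subset X_i$ of codimension two, and by Lemma \ref{codimtwo} at most $2M$ lie over the same one. If $f$ is not an isomorphism over the generic point of $\Gamma$, then $\Gamma$ is the image of an exceptional divisor of $f$, because $X_i$ is $\Q$-factorial. There are at most $M$ such $\Gamma$. Otherwise $X_i$ is smooth at that point, so $\Gamma\subset\Sing f_*D$. Then $\Gamma$ is a crossing lying on a component with coefficient greater than $2-d$, and its level is less than $d$. Using \eqref{low},
\[ h(d)\le2M\Big(M+\sum_{d'\in\cD,\ d'<d}T(d')\Big)\le2M\Big(M+\sum_{d'\in\cD,\ d'<d}\big(Q+h(d')\big)\Big). \]
Induction over the finite set $\cD$ gives $h(d)\le C_2Q$. The proposition follows from \eqref{low}.
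\end{proof}

\begin{definition} {\rm (Critical steps)}
Step $i$, for $0\le i<\ell$, is \emph{critical} if one of the following holds:
\begin{enumerate}
\item it is a divisorial contraction, or $Y_i\dashrightarrow Y_{i+1}$ contracts a divisor;
\item $\mu(1-A_i(G_j),d)\ne\mu(1-A_{i+1}(G_j),d)$ for some $j$ and some $d\in\cD$;
\item $A_i(G_j)<A_{i+1}(G_j)=\lambda/q$ for some $j$, some $\lambda\in\Lambda$, and some integer $1\le q\le2M$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{critical}
There are at most $C_3=2M+3M^2(2M)^M$ critical steps.
\end{lemma}

\begin{proof}
In the first case $\rho(X_i)$ or $\rho(Y_i)$ drops, which happens at most $2M$ times. For fixed $j$ and $d$, the integer $\mu(1-A_i(G_j),d)$ lies between $0$ and $M$ and is non-increasing in $i$. So the second case occurs at most $M^2\#\Lambda$ times. By \eqref{mono}, the third case occurs at most once for each triple $(j,\lambda,q)$.
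\end{proof}

\begin{proposition}\label{run} {\rm (Length of a run)}
Suppose that the program satisfies the hypothesis of Theorem \ref{main2}. If none of the steps $a,a+1,\dots,a'-1$ is critical, then $a'-a\le C_4P_a$.
\end{proposition}

\begin{proof}
Let $a\le i<a'$. Step $i$ is a flip, and $Y_i\dashrightarrow Y_{i+1}$ is an isomorphism in codimension one. Since $2\in\cD$, the boundaries $B^{(i)}$ and $B^{(i+1)}$ have the same components. So Proposition \ref{compare} applies to these two pairs, with $e=0$, for each $d\in\cD$. In particular $N_i(d)\ge N_{i+1}(d)$. By Lemma \ref{upper} and Proposition \ref{lower},
\begin{equation}\label{range} -C_2MP_a\le N_{a'}(d)\le N_a(d)\le MP_a,\qquad d\in\cD. \end{equation}

Let $q_i$ be the number of components of codimension two of the flipped locus in $X_{i+1}$. For each of them, Lemma \ref{codimtwo} gives a divisor $F$ with that center such that
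\[ A_i(F)<A_{i+1}(F)=\lambda/q,\qquad \lambda\in\Lambda,\quad 1\le q\le2M. \]
If $A_{i+1}(F)\le1$ then $A_i(F)<1$, so $F$ is one of the $G_j$ and the step is critical. Hence $A_{i+1}(F)>1$. It follows that $q=1$ and $\lambda\in\cD$. Moreover $F$ is exceptional over $Y_{i+1}$, and so over $Y_i$. By Proposition \ref{compare},
\[ q_i\le\sum_{d\in\cD}\big(N_i(d)-N_{i+1}(d)\big). \]
Summing over the run and using \eqref{range}, we obtain
\[ \sum_iq_i\le(C_2+1)MP_a\,\#\cD. \]

At most $\sum q_i$ steps of the run have $q_i>0$. In each of the others, the flipping locus has a component of codimension two. By Lemma \ref{cycles}, the number of these other steps is at most
\[ r(X_a)+\sum_iq_i\le P_a+\sum_iq_i. \]
Adding the two bounds proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Consider a program as in Theorem \ref{main2}. By Proposition \ref{growth},
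\[ P_i\le(2M+1)C_1^{\,i+1}. \]
Define integers $L_m$ by
\[ L_0=0,\qquad L_{m+1}=L_m+C_4(2M+1)C_1^{\,L_m+1}+1. \]
By Proposition \ref{run}, a program of length at least $L_{m+1}$ has a critical step $i$ with $L_m\le i<L_{m+1}$. By Lemma \ref{critical}, its length is therefore less than
\[ L(M):=L_{C_3+1}. \]
This proves Theorem \ref{main2}.

For a flip in dimension $n$, the dimensions of the flipping and flipped loci add up to at least $n-1$ \cite[Lemma 5-1-17]{kmm}. This applies to real boundaries too, since each flip of a $\Q$-factorial klt pair is also a flip for a nearby rational boundary. So for $n=3,4$ every program satisfies the hypothesis of Theorem \ref{main2}. For $n\le2$ there are no flips, and the length is less than $\rho(X)\le M$. This proves Theorem \ref{main}.
\end{proof}

We record two consequences. For a klt pair that is not $\Q$-factorial, a step of the minimal model program means a birational $(K_{X_i}+\Delta_i)$-negative extremal contraction $X_i\to Z_i$, followed by passage to the log canonical model $X_{i+1}$ over $Z_i$.

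\begin{corollary} {\rm (Arbitrary klt pairs)}
For every projective klt pair of dimension at most four, there is a common bound for the lengths of all its minimal model programs.
\end{corollary}

\begin{proof}
Fix a small $\Q$-factorialization $(X_0',\Delta_0')$ of the given pair. Suppose that $(X_i',\Delta_i')$ is a $\Q$-factorial klt pair with a crepant birational morphism to $(X_i,\Delta_i)$. By \cite{bchm}, some program for it over $Z_i$ ends with a pair $(X_{i+1}',\Delta_{i+1}')$ that has a crepant morphism to $(X_{i+1},\Delta_{i+1})$. This program has at least one step, because $K_{X_i'}+\Delta_i'$ is not nef over $Z_i$. Apply Theorem \ref{main} to $(X_0',\Delta_0')$.
\end{proof}

\begin{corollary} {\rm (Flops)}
Let $(X,\Delta)$ be a $\Q$-factorial klt pair of dimension at most four, for example a Calabi--Yau fourfold, and let $D$ be an effective $\R$-divisor. There is a common bound for the lengths of all sequences of $D$-flops starting from $(X,\Delta)$.
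\end{corollary}

\begin{proof}
Choose $\epsilon>0$ so that $(X,\Delta+\epsilon D)$ is klt. The ray of a $D$-flop is $(K_X+\Delta)$-trivial and $D$-negative. So a sequence of $D$-flops is a program for $(X,\Delta+\epsilon D)$.
\end{proof}

\end{document}
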